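# An exponential gap between linear and semidefinite lifts of 0/1 polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct explicit 0/1 polytopes, indexed by primes $p$, that have semidefinite lifts of size $p^{O(1)}$ and linear extension complexity $2^{\Theta(p\log p)}$. This answers the question of Fawzi, Gouveia, Parrilo, Robinson and Thomas on the gap between the psd rank and the nonnegative rank of a polytope. The largest gap previously known was nearly quadratic. The construction also separates semidefinite lifts from second-order cone lifts, and from lifts over products of arbitrary cones of bounded dimension.

## 1. Introduction

A *lift* of a polytope $P$ over a closed convex cone $\mathcal K$ expresses $P$ as an affine image of an affine slice of $\mathcal K$. We use three measures of size.

- $\mathrm{xc}_{\rm LP}(P)$ is the least $r$ such that $P$ has a lift over $\mathbb R^r_+$.
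- $\mathrm{xc}_{\rm PSD}(P)$ is the least $r$ such that $P$ has a lift over the cone of real positive semidefinite $r\times r$ matrices.
- $\mathrm{xc}_d(P)$ is the least $r$ such that $P$ has a lift over a product of $r$ closed convex cones, each of dimension at most $d$.

The first two are the nonnegative rank and the psd rank of the slack matrix of $P$ [Y, GPT]. Always $\mathrm{xc}_{\rm PSD}\le \mathrm{xc}_{\rm LP}$. A basic open problem, posed in [FGPRT, Section 9], is to find polytopes for which the gap is large, for instance exponential.

### Previous results

The largest gap for polytopes that I know of is due to Fawzi, Saunderson and Parrilo [FSP]. They give trigonometric cyclic polytopes in $\mathbb R^{2k}$ with $\mathrm{xc}_{\rm PSD}=O(k\log k)$ and $\mathrm{xc}_{\rm LP}=\Omega(k^2)$.

Exponential or weakly exponential separations were known for general nonnegative matrices [FMPTW] and for approximate formulations [BFPS, KMR]. These do not settle the problem, because their small semidefinite programs need not project onto polytopes.

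The classical candidates are stable set polytopes of perfect graphs on $k$ vertices, for which $\mathrm{xc}_{\rm PSD}=k+1$. They have linear lifts of size $k^{O(\log k)}$ [Y], and I know of no superpolynomial lower bound for them; see [HL].

### The new result

**Theorem 1.** Fix an integer $g\ge1$. For every sufficiently large prime $p$, the polytope $P=P_{p,g}$ defined in Section 2 is a 0/1 polytope with the following properties.

1. $\mathrm{xc}_{\rm PSD}(P)=O(p^{24g+132})$.
2. $\mathrm{xc}_{\rm LP}(P)\ge p^{gp/4}$.
3. $\mathrm{xc}_d(P)\ge p^{p/4}$ for every $d\ge 1$ with $7d+1\le g$.

Taking $g=1$ gives an infinite family of 0/1 polytopes with
$$\mathrm{xc}_{\rm LP}(P)\ \ge\ 2^{\,\mathrm{xc}_{\rm PSD}(P)^{1/156}}.$$
This is optimal up to the constant $1/156$, which I have not tried to improve. Indeed, a 0/1 polytope has at most $2^{\dim P}$ vertices, and $\dim P<\mathrm{xc}_{\rm PSD}(P)$ by [GRT]. So $\mathrm{xc}_{\rm LP}\le 2^{\mathrm{xc}_{\rm PSD}}$ for all 0/1 polytopes.

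A second-order cone of dimension $k$ has a lift over a product of at most $k$ cones of dimension at most three. Part 3 therefore separates semidefinite lifts from second-order cone lifts in the same way. It also covers exponential cones, power cones, and semidefinite programs with any fixed block size.

### Method and credits

One step of our proof resembles the trinomial method of Bogart, Gouveia and Torres [BGT]. They study semidefinite lifts by writing slacks as squared moduli. A three-term relation satisfied by two related points forces a local constraint on a cross term. They chain these constraints by linear elimination until they reach a contradiction, and so rule out small lifts.

We chain three-term relations to build a small lift. Our two points are two Reed–Solomon codewords, and the three-term relations are the steps of Lagrange interpolation. Chaining them gives a sum-of-squares proof that two distinct codewords cannot both satisfy an instance of a certain constraint problem (Lemma 3). This one certificate yields both the integrality of the polytope and the exactness of the lift. No theorem of [BGT] is needed.

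Several ideas come from the following sources.

- Lifts from sums of squares in a function space are standard [FSP].
- The pigeonhole identity in Lemma 3 is the usual semidefinite clique-versus-colouring bound, going back to Lovász.
- Decoding by applying a distance certificate to two copies of a pseudo-expectation appears in [JST].
- The lower bound uses hyperplane separation [R] and a variant of the rectangle decompositions of [GLMWZ, KMR]. We prove this variant in full, since one side of our rectangles ranges over a code rather than a product set.

Beyond standard convex duality, the only external result used in the proof is Weil's bound.

## 2. The polytope

Fix $g\ge1$ and a prime $p\ge5$. Put
$$q=p^{4g+21},\qquad G=\mathbb F_q^2,\qquad M=|G|=q^2,\qquad n=p(p+1),\qquad L=16p.$$

### A coloured parabola

Let $\mathrm{Tr}:\mathbb F_q\to\mathbb F_p$ be the trace. For $c\in\mathbb F_p$ let
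$$S_c=\{(\tau,\tau^2):\mathrm{Tr}(\tau^3)=c\},\qquad S=\bigcup_cS_c.$$
Points of $S_c$ have *colour* $c$. For $u,v\in G$, set $\mathrm{bad}(u,v)=0$ if $u$ and $v$ both lie in $S$ and have different colours. Otherwise set $\mathrm{bad}(u,v)=1$.

Means and Fourier coefficients on $G$ are taken with respect to the uniform probability measure.

**Lemma 2.**

(a) There is a map $\gamma:G\setminus\{0\}\to\mathbb F_p$ such that $\gamma(u-u')$ is the colour of $u$ whenever $u,u'\in S$ are distinct.

(b) Each $S_c$ is nonempty. The function $\varphi_c=(M/|S_c|)\mathbf 1_{S_c}$ has mean $1$, and its other Fourier coefficients have modulus at most $\lambda:=4p/\sqrt q$.

*Proof.* (a) If $\tau\ne\tau'$, then $(\tau-\tau',\tau^2-\tau'^2)$ determines both $\tau-\tau'$ and $\tau+\tau'$. Since $p$ is odd, it determines $\tau$. Define $\gamma$ arbitrarily on the remaining elements.

(b) Let $\psi(y)=e^{2\pi i\mathrm{Tr}(y)/p}$. Weil's bound [LN, Theorem 5.38] states that $|\sum_{\tau\in\mathbb F_q}\psi(f(\tau))|\le(k-1)\sqrt q$ if $f$ is a polynomial of degree $k\ge1$ coprime to $p$. For $\alpha,\beta\in\mathbb F_q$,
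$$\sum_{u\in S_c}\psi(\alpha u_1+\beta u_2)=\frac1p\sum_{b\in\mathbb F_p}e^{-2\pi ibc/p}\sum_{\tau\in\mathbb F_q}\psi(b\tau^3+\beta\tau^2+\alpha\tau).$$
For $(\alpha,\beta)\ne0$, this has modulus at most $2\sqrt q$. For $(\alpha,\beta)=0$, it gives $|S_c|\ge q/p-2\sqrt q\ge q/(2p)$. Dividing gives the bound $\lambda$. ∎

### The code

Fix distinct $\xi_1,\dots,\xi_n\in\mathbb F_q$, and let
$$C=\big\{\,w\in G^n:\ w_j=(f_1(\xi_j),f_2(\xi_j))\text{ for some } f_1,f_2\in\mathbb F_q[X]\text{ of degree}<p\,\big\}.$$
By interpolation, any $p$ coordinates of a uniformly random $w\in C$ are independent and uniform in $G$. Moreover, every coordinate is a fixed $\mathbb F_q$-linear combination of any $p$ given coordinates.

Partition $[n]$ into $p+1$ *blocks* $I_0,\dots,I_p$ of size $p$.

### Definition of the polytope

A *test* is a triple $(\ell,j,k)$ with $\ell\in[L]$ and $1\le j<k\le n$. There are $m=L\binom n2=O(p^5)$ tests. Let $N=mM^2$, and let $Q\subset\mathbb R^N$ be the product of simplices given by
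$$x_{\ell jk}^{uv}\ge0\quad(u,v\in G),\qquad \sum_{u,v\in G}x_{\ell jk}^{uv}=1\quad\text{for each test }(\ell,j,k).$$
A vertex of $Q$ chooses one pair $(u,v)$ for each test. A codeword $w$ *fails* that test if $\mathrm{bad}(w_j-u,w_k-v)=1$. For $x\in Q$ and $w\in C$, define
$$\mathrm{viol}_\ell(x,w)=\sum_{j<k}\sum_{u,v}x_{\ell jk}^{uv}\,\mathrm{bad}(w_j-u,w_k-v),\qquad \mathrm{viol}=\sum_{\ell=1}^L\mathrm{viol}_\ell .$$
These functions are linear in $x$. Our polytope is
$$P=\{x\in Q:\ \mathrm{viol}(x,w)\ge1\ \text{ for all }w\in C\}.$$

For $a\in G^n$, let $x^a$ be the vertex of $Q$ that chooses $(a_j,a_k)$ in every test $(\ell,j,k)$. The $n>p$ points $w_j-a_j$ cannot all lie in $S$ with pairwise distinct colours. Hence $x^a\in P$ for every $a$.

## 3. Integrality and the semidefinite lift

### A function space

For each $i\in[n]$ and each block $I=\{j_1,\dots,j_p\}$, write $w_i=\sum_{h=1}^p\mu_hw_{j_h}$ on $C$. Define partial sums $\sigma_h:C\to G$, depending on $i$ and $I$, by
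$$\sigma_0=0,\qquad \sigma_h=\sigma_{h-1}+\mu_hw_{j_h}.\tag{1}$$
Thus $\sigma_p=w_i$.

A *window* is one of the following maps $C\to G^3$:

- $(w_i,w_j,w_k)$, for any $i,j,k\in[n]$;
- $(w_i,\sigma_{h-1},w_{j_h})$, for any $i$, $I$ and $h$ as above.

Let $V$ be the span of all real functions on $C$ that factor through a single window. It contains the constants, and
$$\dim V\le(n^3+n^2)M^3 .$$

For a space $W$ of real functions, let $\mathrm{SOS}(W)$ be the cone of sums of squares of elements of $W$. Regard $V\otimes V$ as a space of functions of $(w,w')\in C\times C$.

Call a function of $(w,w')$ *local* if it depends only on the values of a single window at $w$ and at $w'$. Local functions lie in $V\otimes V$. A nonnegative local function lies in $\mathrm{SOS}(V\otimes V)$, because its pointwise square root is local. Likewise, a nonnegative function of a single window lies in $\mathrm{SOS}(V)$.

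### The certificate

Put $e_i(w,w')=\mathbf 1[w_i\ne w_i']$.

**Lemma 3.** For every $x\in Q$, $\ell\in[L]$ and $i\in[n]$,
$$\mathrm{viol}_\ell(x,w)+\mathrm{viol}_\ell(x,w')-\tfrac12e_i(w,w')\ \in\ \mathrm{SOS}(V\otimes V).\tag{2}$$

*Proof.* **Step 1: chaining the three-term relations.** Fix a block $I$ and put $\epsilon_h=\mathbf 1[\sigma_h(w)\ne\sigma_h(w')]$. Both $w$ and $w'$ satisfy (1), so $\epsilon_h\le\epsilon_{h-1}+e_{j_h}$. Therefore
$$\sum_{j\in I}e_j-e_i=\sum_{h=1}^p(\epsilon_{h-1}+e_{j_h}-\epsilon_h)\tag{3}$$
is a sum of nonnegative local functions. Each summand stays local after multiplication by $e_i$.

**Step 2: conflicts.** Define
$$y_{jc}=\mathbf 1[w_j\ne w'_j\text{ and }\gamma(w_j-w'_j)=c],\qquad \mathrm{cf}_{jk}=\sum_cy_{jc}y_{kc},\qquad \mathrm{cf}=\sum_{j<k}\mathrm{cf}_{jk}.$$
Note that $\mathrm{cf}_{jk}\in\{0,1\}$. We claim that for all $u,v\in G$,
$$\mathrm{bad}(w_j-u,w_k-v)+\mathrm{bad}(w'_j-u,w'_k-v)-\mathrm{cf}_{jk}\ \ge0 .$$
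Otherwise $\mathrm{cf}_{jk}=1$ and both $\mathrm{bad}$ terms vanish. Then $w_j-u$ and $w_j'-u$ are distinct points of $S$, so $w_j-u$ has colour $\gamma(w_j-w_j')$ by Lemma 2(a). Similarly $w_k-v$ has colour $\gamma(w_k-w_k')$. These colours agree because $\mathrm{cf}_{jk}=1$. This contradicts $\mathrm{bad}(w_j-u,w_k-v)=0$.

The left side of the claimed inequality is local. Multiplying it by $x_{\ell jk}^{uv}$ and summing gives
$$\mathrm{viol}_\ell(x,w)+\mathrm{viol}_\ell(x,w')-\mathrm{cf}\ \in\ \mathrm{SOS}(V\otimes V).\tag{4}$$

**Step 3: pigeonhole.** Let $Y_c=\sum_jy_{jc}$. Then $\sum_cY_c=\sum_je_j$ and $\sum_cY_c^2=2\,\mathrm{cf}+\sum_je_j$. There are $p$ colours and $p+1$ blocks, so
$$2\,\mathrm{cf}=\sum_c(Y_c-1)^2+\sum_I\Big(\sum_{j\in I}e_j-1\Big)+1 .$$
Multiply by $e_i=e_i^2$ and rearrange:
$$2\,\mathrm{cf}-e_i=2\sum_{j<k}(1-e_i)\,\mathrm{cf}_{jk}+\sum_c\big(e_i(Y_c-1)\big)^2+\sum_Ie_i\Big(\sum_{j\in I}e_j-e_i\Big).$$
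The first sum consists of nonnegative local functions. In the second, $e_i(Y_c-1)=\sum_je_iy_{jc}-e_i$ lies in $V\otimes V$. The third lies in $\mathrm{SOS}(V\otimes V)$ by Step 1. So $2\,\mathrm{cf}-e_i\in\mathrm{SOS}(V\otimes V)$. Adding half of this to (4) gives (2). ∎

*Remark.* Step 1 is the counterpart of the cross-term computation in [BGT]. Put $\zeta(u,v)=(\mathbf 1_{\{u\}}-\mathbf 1_{\{v\}})/\sqrt2\in\mathbb R^G$, a vector whose squared Euclidean norm is $\mathbf 1[u\ne v]$. Squaring the relation $\zeta(u,0)=\zeta(u,v)+\zeta(v,0)$ produces a cross term. In [BGT] the cross term must vanish. Here it is nonpositive, and taking $u=\sigma_h(w-w')$ and $v=\sigma_{h-1}(w-w')$ gives the inequality of Step 1.

### Two consequences

**Proposition 4.** Every vertex of $P$ is a vertex of $Q$. In particular, $P$ is a 0/1 polytope.

*Proof.* Summing (2) over $\ell$ gives $\mathrm{viol}(x,w)+\mathrm{viol}(x,w')\ge L/2>2$ for all $x\in Q$ and $w\ne w'$. So at most one inequality $\mathrm{viol}(x,w)\ge1$ is tight at any point of $P$.

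Suppose $x$ is a vertex of $P$ but not of $Q$. Then exactly one such inequality is tight at $x$, and $x$ lies in the relative interior of an edge of $Q$ on which that function $\mathrm{viol}(\cdot,w)$ is nonconstant. The endpoints of the edge differ in a single test, so their values of $\mathrm{viol}(\cdot,w)$ are consecutive integers. This contradicts $\mathrm{viol}(x,w)=1$. ∎

**Proposition 5.** For every $x\in P$, the function $\mathrm{viol}(x,\cdot)-1$ on $C$ lies in $\mathrm{SOS}(V)$.

*Proof.* By convexity and Proposition 4, we may assume that $x$ is a vertex of $Q$. Write $F=\mathrm{viol}(x,\cdot)$ and $F_\ell=\mathrm{viol}_\ell(x,\cdot)$. Then $F$ is the sum of the failure indicators of the tests, and each of these lies in $\mathrm{SOS}(V)$.

The cone $\mathrm{SOS}(V)$ is closed. Indeed, it is generated by the compact set $\{f^2:f\in V,\ \sum_wf(w)^2=1\}$, which lies in a hyperplane avoiding the origin.

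Suppose $F-1\notin\mathrm{SOS}(V)$. Then some linear functional $\Lambda$ on $\mathbb R^C$ is nonnegative on $\mathrm{SOS}(V)$ and satisfies $0\le\Lambda(F)<\Lambda(1)$. Normalise it so that
$$\Lambda(1)=1,\qquad\Lambda(F)<1.$$

If $\Lambda'$ is also nonnegative on $\mathrm{SOS}(V)$, then $\Lambda\otimes\Lambda'$ is nonnegative on $\mathrm{SOS}(V\otimes V)$. This is because its moment matrix is a Kronecker product of two positive semidefinite matrices.

**Step 1: $\Lambda$ concentrates near one codeword.** Apply $\Lambda\otimes\Lambda$ to (2) and sum over $\ell$. This gives
$$(\Lambda\otimes\Lambda)(e_i)\le\frac{4\Lambda(F)}L<\frac1{4p}.$$
The numbers $\pi_i(u)=\Lambda(\mathbf 1[w_i=u])$ form a probability distribution on $G$, and
$$(\Lambda\otimes\Lambda)(e_i)=1-\sum_u\pi_i(u)^2\ge1-\max_u\pi_i(u).$$
So for each $i$ there is $u_i\in G$ with $\Lambda(\mathbf 1[w_i\ne u_i])<1/(4p)$.

Let $w^*$ be the codeword with $w^*_j=u_j$ for $j\in I_0$. Put $\eta_i=\Lambda(e_i(\cdot,w^*))\ge0$ and $\eta=\max_i\eta_i$. Applying $\Lambda$ to (3) with $I=I_0$ and $w'=w^*$ gives $\eta_i\le\sum_{j\in I_0}\eta_j<1/4$. Thus $\eta<1/4$.

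**Step 2: $w^*$ fails exactly one test.** It fails at least one, since $x\in P$. Let $f$ be the failure indicator of a test $(\ell,j,k)$ that $w^*$ fails. Then $f+e_j(\cdot,w^*)+e_k(\cdot,w^*)-1$ is a nonnegative function of one window. Hence
$$\Lambda(f)\ge1-2\eta>\tfrac12 .$$
Since $\Lambda(F)<1$, there is only one such test. Let $\ell_0$ be its first index.

**Step 3: contradiction.** For $\ell\ne\ell_0$ we have $F_\ell(w^*)=0$. Apply $\Lambda\otimes\Lambda'$ to (2), where $\Lambda'$ is evaluation at $w^*$ and $i$ is chosen with $\eta_i=\eta$. This gives $\Lambda(F_\ell)\ge\eta/2$. Therefore
$$\Lambda(F)\ge1-2\eta+(L-1)\eta/2\ge1,$$
a contradiction. ∎

*Proof of Theorem 1(1).* Let $\mathbf v(w)$ be the vector of values at $w$ of a basis of $V$. Then
$$P=\big\{x\in Q:\ \exists Z\succeq0\ \text{ with }\ \mathrm{viol}(x,w)-1=\mathbf v(w)^{\mathsf T}Z\,\mathbf v(w)\ \text{ for all }w\in C\big\}.$$
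The inclusion $\subseteq$ is Proposition 5, and $\supseteq$ is immediate. The equations are affine in $(x,Z)$, so polynomially many of them imply the rest. The only inequalities are $\mathrm{diag}(x)\oplus Z\succeq0$. Hence
$$\mathrm{xc}_{\rm PSD}(P)\le N+\dim V=O(p^6q^6)=O(p^{24g+132}).\qquad∎$$

## 4. A test function that is almost nonnegative on rectangles

Consider the matrix of slacks
$$X(a,w)=\mathrm{viol}(x^a,w)-1=L\sum_{j<k}\mathrm{bad}(z_j,z_k)-1,\qquad z=w-a,$$
indexed by $(a,w)\in G^n\times C$. Its entries lie in $[0,m]$.

From now on, $\mathbb E$ denotes expectation over independent uniform $a\in G^n$ and $w\in C$. Under this distribution $z$ is uniform in $G^n$.

For an index set $T$ of size at most $p$, let $\mathbb E_c$ denote the average over all injections $c:T\to\mathbb F_p$. A uniformly random injection restricts to a uniformly random injection on any subset, so $T$ may be enlarged without changing such an average.

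Put $t=\lfloor p/3\rfloor$ and define
$$\nu(a,w)=\sum_{T\subseteq[n],\ |T|\le2t}\ \mathbb E_c\prod_{j\in T}\big(\varphi_{c_j}(z_j)-1\big).$$

When $\nu$ is integrated against a function of $(z_j,z_k)$, every term with $T\not\subseteq\{j,k\}$ contributes zero. The remaining terms sum to $\mathbb E_c\,\varphi_{c_j}(z_j)\varphi_{c_k}(z_k)$. This is a probability density supported on pairs with $\mathrm{bad}(z_j,z_k)=0$. Hence $\mathbb E\nu=1$ and
$$\mathbb E[\nu X]=-1.\tag{5}$$
Since $|\varphi_c-1|$ has mean at most $2$, we also have
$$\mathbb E|\nu|\le\sum_{|T|\le2t}2^{|T|}\le K:=(2n+1)^{2t}.\tag{6}$$

A *rectangle* is a set $A\times B$ with $A\subseteq G^n$ and $B\subseteq C$. Put $\Gamma=p^g$.

**Lemma 6.** If $p$ is sufficiently large in terms of $g$, then every rectangle $R$ satisfies
$$\mathbb E[\nu\mathbf 1_R]\ge-2\Gamma^{-t}.$$

*Proof.* Set
$$\theta=\Gamma(2n+1)^2,\qquad\omega=1+n\ln M,\qquad\kappa=4\omega(p+2)\theta .$$
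Then $n\lambda\kappa=O_g(p^{g+10}q^{-1/2}\log p)=O_g(p^{-g-1/2}\log p)$. So for large $p$,
$$n\lambda\kappa\le\frac1{2\Gamma}.\tag{7}$$

For $u\in G$, let $\Phi(u)=1+\max_c|\varphi_c(u)-1|$. Since $\Phi\le2+\sum_c\varphi_c$, the mean of $\Phi$ is at most $p+2$.

A *cell* with index set $J$, where $|J|\le3t$, is a set
$$D=\{(a,w)\in G^n\times C:\ a_J=\alpha,\ w_J=\beta\}.$$
It has probability $M^{-2|J|}$, because $3t\le p$. The values $z_j$ for $j\in J$ are constant on $D$. Define
$$\mathrm{wt}(D)=M^{-2|J|}\prod_{j\in J}\Phi(z_j).$$

We prove, by downward induction on $|J|$, that every rectangle $R\subseteq D$ satisfies
$$\mathbb E[\nu\mathbf 1_R]\ge-2\Gamma^{-t}\,\theta^{|J|}\,\mathrm{wt}(D).\tag{8}$$
The lemma is the case $J=\emptyset$.

**Base case: $t<|J|\le3t$.** Conditionally on $D$, the $z_j$ with $j\notin J$ are independent and uniform. Hence
$$\mathbb E\big[|\nu|\,\big|\,D\big]\le\sum_{|T|\le2t}2^{|T\setminus J|}\prod_{j\in T\cap J}(\Phi(z_j)-1)\le K\prod_{j\in J}\Phi(z_j).$$
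So $|\mathbb E[\nu\mathbf 1_R]|\le K\,\mathrm{wt}(D)$. Since $K=\Gamma^{-t}\theta^t$, this gives (8).

**Inductive step: $|J|\le t$.** Let $R=A\times B\subseteq D$. Call a set $A'\subseteq G^n$ *spread* if
$$|\{a\in A':a_U=\alpha'\}|\le(\kappa/M)^{|U|}\,|A'|$$
for all $U\subseteq[n]\setminus J$ with $1\le|U|\le2t$ and all $\alpha'\in G^U$. The empty set is spread.

*Decomposition.* Start with $A$. While the remaining set is not spread, choose a violating pair $(U_i,\alpha_i)$ and remove the set $A_i$ of remaining strings with $a_{U_i}=\alpha_i$. The process ends with a spread set $A_0$. If $r_i$ strings remain just before step $i$, then
$$\sum_{i\ge1}(\kappa/M)^{|U_i|}\le\sum_{i\ge1}\frac{|A_i|}{r_i}\le\sum_{k=1}^{|A|}\frac1k\le\omega.\tag{9}$$
Decompose $B$ in the same way into a spread set $B_0$ and sets $B_i$ with index sets $U_i'$. The analogue of (9) holds for the $U_i'$.

Now $R$ is the disjoint union of $R_0=A_0\times B_0$, the rectangles $A_i\times B$, and the rectangles $A_0\times B_i$, where $i\ge1$.

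*The part outside $R_0$.* Split $A_i\times B$ according to the value of $w_{U_i}$. Each piece is a rectangle inside a cell with index set $J\cup U_i$. This set has more than $|J|$ and at most $3t$ elements. Since $\Phi$ has mean at most $p+2$, the weights of these $M^{|U_i|}$ cells sum to at most
$$\mathrm{wt}(D)\,\big((p+2)/M\big)^{|U_i|}.$$
Split $A_0\times B_i$ in the same way, according to the value of $a_{U_i'}$.

We have $\theta(p+2)=\kappa/(4\omega)$, and every $U_i$ and $U_i'$ is nonempty. So by (9), the cells $D'$ of all these pieces, with index sets $J'$, satisfy
$$\sum_{D'}\theta^{|J'|}\mathrm{wt}(D')\le\theta^{|J|}\mathrm{wt}(D)\cdot\frac{2\omega}{4\omega}.$$
The induction hypothesis now gives
$$\mathbb E[\nu\mathbf 1_{R\setminus R_0}]\ge-\Gamma^{-t}\theta^{|J|}\mathrm{wt}(D).\tag{10}$$

*The spread part $R_0$.* Assume $R_0$ is nonempty, since otherwise it contributes zero. For $U\subseteq[n]\setminus J$ with $|U|\le2t$, and an injection $c:J\cup U\to\mathbb F_p$, put
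$$\Delta(U,c)=\mathbb E\Big[\prod_{j\in U}(\varphi_{c_j}(z_j)-1)\ \Big|\ R_0\Big].$$
Conditionally on $R_0$, the strings $a_U$ and $w_U$ are independent. By spreadness, their densities $f,f'$ with respect to the uniform measure on $G^U$ are at most $\kappa^{|U|}$. Hence $\|f\|_2,\|f'\|_2\le\kappa^{|U|/2}$.

By Lemma 2(b), every Fourier coefficient of $\prod_{j\in U}(\varphi_{c_j}-1)$ on $G^U$ has modulus at most $\lambda^{|U|}$. So convolution with this function has operator norm at most $\lambda^{|U|}$ on $L^2$. Since $z_U=w_U-a_U$,
$$|\Delta(U,c)|\le\lambda^{|U|}\|f\|_2\|f'\|_2\le(\lambda\kappa)^{|U|}.\tag{11}$$

Group the terms of $\nu$ by $U=T\setminus J$:
$$\mathbb E[\nu\mid R_0]=\sum_U\mathbb E_c\big[\Pi(U,c)\,\Delta(U,c)\big],\qquad\Pi(U,c)=\sum_{\substack{T'\subseteq J\\|T'|\le2t-|U|}}\ \prod_{j\in T'}(\varphi_{c_j}(z_j)-1).$$

If $|U|\le t$, then every subset of $J$ occurs in $\Pi(U,c)$. So $\Pi(U,c)=\prod_{j\in J}\varphi_{c_j}(z_j)\ge0$, and its average $\rho$ over $c$ does not depend on $U$. Also $\Delta(\emptyset,c)=1$. By (7) and (11), the terms with $|U|\le t$ sum to at least
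$$\rho\Big(1-\sum_{k\ge1}(n\lambda\kappa)^k\Big)\ge0 .$$

If $|U|>t$, we use $|\Pi(U,c)|\le\prod_{j\in J}\Phi(z_j)$. These terms have total modulus at most
$$\prod_{j\in J}\Phi(z_j)\sum_{k>t}(n\lambda\kappa)^k\le\Gamma^{-t}\prod_{j\in J}\Phi(z_j).$$

Since $R_0$ has probability at most $M^{-2|J|}$, we obtain $\mathbb E[\nu\mathbf 1_{R_0}]\ge-\Gamma^{-t}\mathrm{wt}(D)$. Adding (10) proves (8). ∎

## 5. The lower bounds

We need one direction of the factorization theorem of [Y, GPT].

**Lemma 7.** If $P$ has a lift over a product of $r$ closed convex cones of dimension at most $d$, then $X=X_0+\dots+X_r$, where each $X_i$ has rank at most $d$ and entries in $[0,m]$.

*Proof.* Write $P=\pi(\mathcal K\cap\mathcal L)$, where $\mathcal K=\prod_{i=1}^r\mathcal K_i$ and $\mathcal L$ is an affine subspace. Replace $\mathcal K$ by its smallest face containing $\mathcal K\cap\mathcal L$, and work in the span of that face. A face of a product is a product of faces. So we may assume that $\mathcal L$ meets the interior of $\mathcal K$.

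By strong conic duality, for each $w\in C$ there are $b_0(w)\ge0$ and $b_i(w)\in\mathcal K_i^*$ such that
$$\mathrm{viol}(\pi(y),w)-1=b_0(w)+\sum_{i=1}^r\langle b_i(w),y_i\rangle\qquad\text{for all }y\in\mathcal K\cap\mathcal L.$$
Choose a preimage $y(a)\in\mathcal K\cap\mathcal L$ of each $x^a$. Set $X_0(a,w)=b_0(w)$ and $X_i(a,w)=\langle b_i(w),y_i(a)\rangle$. These matrices are nonnegative and have rank at most $d$. They sum to $X$, so their entries are at most $m$. ∎

*Proof of Theorem 1(2).* A matrix $Y$ of rank at most one with entries in $[0,m]$ can be written as $m\,f(a)f'(w)$ with $0\le f,f'\le1$. Decomposing $f$ and $f'$ into level sets expresses $Y/m$ as an average of rectangle indicators. So Lemma 6 gives
$$\mathbb E[\nu Y]\ge-2m\Gamma^{-t}.\tag{12}$$
Apply Lemma 7 with $d=1$ and $r=\mathrm{xc}_{\rm LP}(P)$. By (5) and (12),
$$\mathrm{xc}_{\rm LP}(P)+1\ge\frac{p^{g\lfloor p/3\rfloor}}{2m}.$$
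Since $m=O(p^5)$, we get $\mathrm{xc}_{\rm LP}(P)\ge p^{gp/4}$ for large $p$. ∎

The definition of $P$ uses $N+M^p$ inequalities. So in fact $\mathrm{xc}_{\rm LP}(P)=2^{\Theta(p\log p)}$ for fixed $g$.

*Proof of Theorem 1(3).* Let $Y$ have rank at most $d$ and entries in $[0,m]$. Among the rows of $Y$, choose a basis of the row space that spans a parallelepiped of maximum volume. By Cramer's rule, every row is a combination of the basis rows with coefficients in $[-1,1]$.

Let $0<\delta\le1$. Partition the rows into at most $(3d/\delta)^d$ classes so that, within each class, each coefficient varies by at most $\delta/d$. Replace every row by a fixed representative of its class. This changes each entry by at most $\delta m$. The new matrix is a sum of at most $(3d/\delta)^d$ matrices of rank at most one with entries in $[0,m]$. By (6) and (12),
$$\mathbb E[\nu Y]\ge-m\big(\delta K+2(3d/\delta)^d\,\Gamma^{-t}\big).$$

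Since $2n+1\le p^3$, we have $K\le p^{6t}$. Take $\delta=p^{-7t}$. As $g\ge7d+1$,
$$\mathbb E[\nu Y]\ge-m\big(1+2(3d)^d\big)p^{-t}.$$
Lemma 7 and (5) now give
$$\mathrm{xc}_d(P)+1\ge\frac{p^{\lfloor p/3\rfloor}}{m\,(1+2(3d)^d)}.$$
Hence $\mathrm{xc}_d(P)\ge p^{p/4}$ for large $p$. ∎
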